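\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wloc}{W^{1,p}_{\rm loc}(\overline{\bP})}
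\newcommand{\Hloc}{H^1_{\rm loc}(\overline{\bP})}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Extension operators and large-scale regularity\\ on all conducting random domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study connected, stationary ergodic, locally Lipschitz domains. No bound is assumed on Lipschitz constants, holes, bottlenecks or correlations. We prove that the effective $p$-conductivity is positive if and only if there are linear extension operators which reproduce functions outside a stationary set of arbitrarily small density and which are bounded from $W^{1,p}$ to $W^{1,p}$, with a deterministic constant and no loss in the exponent.

For $p=2$ the same condition implies large-scale $C^{1,\alpha}$-regularity for the Neumann problem, for every $\alpha<1$. It also implies a Liouville theorem: every harmonic function of growth $O(|x|^\kappa)$, $\kappa<2$, is an affine function of the harmonic coordinates. Finally, we show that a random porous body is geometrically rigid in the sense of nonlinear elasticity if and only if it conducts.
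\end{abstract}

\tableofcontents

\section{Introduction}

Stochastic homogenization began in 1979 with Kozlov \cite{Koz} and Papanicolaou and Varadhan \cite{PV}. In the same year, Cioranescu and Saint Jean Paulin \cite{CSJP} treated a body with periodic holes by extending the solutions into the holes. For periodic geometries this method is complete, since every connected periodic Lipschitz domain has uniformly bounded extension operators \cite{ACDP}. On random domains, Zhikov homogenized linear equations without any extension \cite{Zh,JKO}, but extension operators have been constructed only under quantitative hypotheses. Guillen and Kim \cite{GK} assume minimal smoothness. Heida \cite{H,H1} allows unbounded holes and Lipschitz constants under moment conditions, and obtains operators from $W^{1,p}$ to $W^{1,r}$ with $r<p$. Heida, Jahnel and Vu \cite{HJV} regularize the geometry instead, and ask whether positive effective conductivity might be the only relevant property.

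Regularity theory is in a similar state. The large-scale estimates of Avellaneda and Lin \cite{AL} were carried over to uniformly elliptic random coefficients by Armstrong and Smart \cite{AS} and by Gloria, Neukamm and Otto \cite{GNO}. The results for degenerate media that we know of all need quantitative input. Examples are moment conditions on the coefficients and their inverses \cite{BFO}, the geometry of Bernoulli percolation \cite{BDKY,AD}, coarse-grained ellipticity bounds across scales \cite{AK}, and volume regularity together with isoperimetric inequalities \cite{Tak}. Here we develop both theories without such input.

\subsubsection*{The Problem}

\begin{assumption}\label{ass}
Let $d\ge2$ and let $(\tau_x)_{x\in\Rd}$ be a measurable, measure preserving, ergodic action on a probability space $(\Omega,\mathcal F,\P)$. Let $\bP\in\mathcal F$ be such that $\bP(\omega)=\{x:\tau_x\omega\in\bP\}$ is almost surely nonempty, open, connected and locally Lipschitz. We write $\theta=\P(\bP)>0$.
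\end{assumption}

This assumption is in force throughout. We usually omit $\omega$ and identify a random variable $f$ with the stationary function $x\mapsto f(\tau_x\omega)$. For $1<p<\infty$, the space $\Wloc$ consists of the functions that lie in $W^{1,p}(\bP\cap B_R)$ for every $R$. For a ball $B$ we consider
\begin{equation}\label{eq:pde}
-\Delta u=g\quad\text{in }\bP\cap B,\qquad \partial_\nu u=0\quad\text{on }\partial\bP\cap B .
\end{equation}
This means that $u\in H^1(\bP\cap B)$ and $\int_\bP\nabla u\cdot\nabla\varphi=\int_\bP g\varphi$ for all $\varphi\in H^1(\bP)$ that vanish outside a compact subset of $B$. If this holds with $g=0$ for all $B$, we call $u$ \emph{harmonic}.

\begin{problem}\label{prob1}
Characterize the domains that admit uniformly bounded extension operators.
\end{problem}

\begin{problem}\label{prob2}
Find conditions under which the solutions of \eqref{eq:pde} have, on large scales, the regularity of solutions on $\Rd$.
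\end{problem}

Sufficient conditions for the first problem are the subject of \cite[Problem 1.1]{H}. We answer both problems with one condition. Write $\av f=\E[\one_\bP f]$. Let $\cW^p$ be the space of stationary $\psi$ with realizations in $\Wloc$ and $\av{|\psi|^p+|\nabla\psi|^p}<\infty$. Let $\cV^p$ be the closure of $\{\nabla\psi:\psi\in\cW^p\}$ in $L^p(\bP;\Rd)$.

\begin{defn}
The domain $\bP$ is \emph{$p$-conducting} if $\Rd\cap\cV^p=\{0\}$, that is, if
\[
a_p(\xi):=\inf_{\psi\in\cW^p}\av{|\xi+\nabla\psi|^p}>0\qquad\text{for all }\xi\neq0 .
\]
\end{defn}

Here $a_p$ is the homogenized $p$-Dirichlet energy. In particular, $a_2(\xi)=\xi\cdot A\xi$ with the effective conductivity matrix $A$.

\subsubsection*{Construction of Extension Operators}

A conducting domain can contain small rooms that are almost cut off from the rest. Then no operator that reproduces $u$ on all of $\bP$ is uniformly bounded, not even into $W^{1,1}$ (Example \ref{ex}). We therefore allow the operator to change $u$ on a fixed stationary set of small density. With this modification Problem \ref{prob1} has a complete answer, and the loss in the exponent disappears.

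\begin{thm}[Extension]\label{thm:ext}
For $1<p<\infty$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\bP$ is $p$-conducting.
\item[(ii)] For every $\delta>0$ there are a stationary set $\bG\subset\bP$ with $\P(\bP\setminus\bG)\le\delta$, a stationary function $\fr$, a deterministic constant $C$, and linear operators $\cU=\cU_\omega:\Wloc\to W^{1,p}_{\rm loc}(\Rd)$ commuting with the shifts, such that almost surely:
\begin{itemize}
\item $\cU u=u$ on $\bG$;
\item $\cU u(x)$ is an average of $u$ over $\bP\cap B_{\fr(x)}(x)$ with respect to a probability measure, and $\sup_{B_R}\fr=o(R)$ as $R\to\infty$;
\item for every open $U\subset\Rd$, with $U^*=\bigcup_{x\in U}B_{\fr(x)}(x)$,
\begin{equation}\label{eq:ext}
\int_U|\nabla\cU u|^p\le C\int_{\bP\cap U^*}|\nabla u|^p,\qquad \int_U|\cU u|^p\le C\int_{\bP\cap U^*}|u|^p .
\end{equation}
\end{itemize}
\item[(iii)] There is a stationary set $\bG\subset\bP$ with $\P(\bG)>0$ such that almost surely, for all small $\eps$, every $u\in W^{1,p}(\eps\bP)$ vanishing outside $B_1$ agrees on $\eps\bG\cap B_1$ with some $v\in W^{1,1}(B_1)$ satisfying $\|\nabla v\|_{L^1(B_1)}\le C(\omega)\|\nabla u\|_{L^p(\eps\bP)}$.
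\end{enumerate}
\end{thm}

The theorem is proved in Section \ref{sec:ext}. The bounds \eqref{eq:ext} are scale invariant, so $\cU_\eps u=\cU[u(\eps\,\cdot)](\cdot/\eps)$ is bounded uniformly in $\eps$. Condition (iii) is weaker than each of the uniform $(r,p)$-Dirichlet extension properties of \cite{H}. Thus all of them imply $\Rd\cap\cV^p=\{0\}$, as is expected in \cite[Section 9.4]{H}; for $p=2$, implications in this direction are classical \cite[Chapter 8]{JKO}. The new part is (i)$\Rightarrow$(ii), which we obtain in two steps.

\paragraph*{Step 1: Poincar\'e inequalities on large subsets}
Positive conductivity provides stationary currents in all directions. From these we show that every large ball contains a large subset on which a Poincar\'e inequality holds with a deterministic constant.

\paragraph*{Step 2: gluing}
We interpolate the averages over these subsets on a Whitney-type covering. Its local scale is a Lipschitz function, so the covering has bounded overlap and no H\"older inequality is needed.

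\subsubsection*{Large-Scale Regularity}

For $p=2$ let $\Phi=(\Phi_1,\dots,\Phi_d)$ be the \emph{harmonic coordinates}: $\Phi_i$ is harmonic and $\nabla\Phi_i\in e_i+\cV^2$ (Section \ref{sec:barrier}).

\begin{thm}[Large-scale $C^{1,\alpha}$-regularity]\label{thm:reg}
Let $\bP$ be $2$-conducting. There is a stationary function $\cX:\bP\to[1,\infty)$ with the following property. For every $\kappa\in(1,2)$ there are a deterministic $C$ and, for almost every $\omega$, a radius $r_*<\infty$ such that $|\Phi(x)|\le C(r_*+|x|+\cX(x))$ and the following holds for all $R\ge r_*$. If $u$ solves \eqref{eq:pde} with $B=B_R$ and
\[
|u|\le N(1+\cX/R)^\kappa,\qquad |g|\le NR^{-2}\qquad\text{in }\bP\cap B_R,
\]
then there are $c\in\R$ and $\xi\in\Rd$ with $|c|+R|\xi|\le CN$ and
\begin{equation}\label{eq:reg}
|u(x)-c-\xi\cdot\Phi(x)|\le CN\Big(\frac{r_*+|x|+\cX(x)}R\Big)^\kappa\qquad\text{for a.e. }x\in\bP\cap B_R .
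\end{equation}
\end{thm}

In particular, solutions with $|u|\le N$ and $g=0$ satisfy the Lipschitz estimate
\[
|u(x)-u(y)|\le CN\,\frac{r_*+|x|+|y|+\cX(x)+\cX(y)}R\qquad\text{for a.e. }x,y\in\bP\cap B_R .
\]

\begin{cor}[Liouville theorem]\label{cor:liou}
Let $\bP$ be $2$-conducting. Almost surely, for every $\kappa\in[1,2)$, the harmonic functions with $|u(x)|\le C(|x|+\cX(x))^\kappa$ for some $C$ form the $(d+1)$-dimensional space $\{c+\xi\cdot\Phi\}$. This space therefore contains every harmonic function of growth $O(|x|^\kappa)$.
\end{cor}

Both statements are proved in Section \ref{sec:reg}. They fail for $\kappa=2$ already when $\bP=\Rd$.

The main difficulty is that $\bP\setminus\bG$ may percolate. It may contain long, weakly attached channels in which $u$ has nothing to do with its values nearby. Caccioppoli's inequality sees these channels and the Poincar\'e inequality does not, so the usual iteration does not close. Our substitute is a function $\Psi\ge|x|^2$ with $\Delta\Psi\le M\one_\bG-1$ (Theorem \ref{thm:barrier}). It shows that the influence of channels of length $R$ on scale $r$ is of order $(r/R)^2$, which is small enough for every $\kappa<2$. The construction of $\Psi$ uses that \eqref{eq:ext} has no loss in the exponent.

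\subsubsection*{Geometric Rigidity}

Elasticity is a main motivation for extension theory on random domains \cite{H1}. The qualitative form of the rigidity theorem of Friesecke, James and M\"uller \cite{FJM} turns out to hold under the same scalar condition.

\begin{thm}[Rigidity]\label{thm:rig}
Let $1<p<\infty$. Then $\bP$ is $p$-conducting if and only if almost surely, for all $\eps_n\to0$ and $u_n\in W^{1,p}(\eps_n\bP\cap B_2;\Rd)$,
\[
\int_{\eps_n\bP\cap B_2}\dist(\nabla u_n,SO(d))^p\to0\quad\Longrightarrow\quad\min_{Q\in SO(d)}\int_{\eps_n\bP\cap B_1}|\nabla u_n-Q|^p\to0 .
\]
\end{thm}

\subsection*{Discussion: Scope of the Results and Origin of the Methods}

We obtain no rates and no moments of $\fr$, $\cX$ or $r_*$. Theorem \ref{thm:reg} uses the maximum principle and concerns scalar equations. For a given model, conductivity still has to be verified; see Section \ref{sec:ex}.

Several devices come from elsewhere. Changing a function on a small set to improve its regularity is the idea of Lipschitz truncation \cite{AF}. The exhaustion with random signs in Lemma \ref{lem:regular} is the argument of Nikishin's theorem \cite{Nik}. A minimal radius that is made Lipschitz appears in \cite{GNO}. The obstacle problem in Lemma \ref{lem:sand} is a relative of the divisible sandpile \cite{LMPU}. The resolvent in Section \ref{sec:reg} is the analytic form of the time change onto a good cluster in \cite{Mat}. Our iteration combines the compactness method of \cite{AL} with the growth-weighted norms used for nonlocal equations in \cite{Ser}.

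\subsection*{Notes}

\subsubsection*{Structure of the article}
Section \ref{sec:pre} collects standard facts. Sections \ref{sec:poi} and \ref{sec:ext} prove Theorem \ref{thm:ext}. Section \ref{sec:barrier} constructs the barrier, and Section \ref{sec:reg} proves Theorem \ref{thm:reg} and Corollary \ref{cor:liou}. Section \ref{sec:rig} proves Theorem \ref{thm:rig}. Section \ref{sec:ex} contains examples.

\subsubsection*{A Remark on Notation}
We write $p'=p/(p-1)$ and $B_R=B_R(0)$. We fix a radial mollifier $\eta\in C_c^\infty(B_1)$ and put $\eta_L=L^{-d}\eta(\cdot/L)$. Dyadic radii are the numbers $1,2,4,\dots$. Constants $C$ are deterministic unless $\omega$ is displayed. Inequalities between functions hold almost everywhere.

\section{Preliminaries}\label{sec:pre}

\subsection{Local Properties}

The following facts hold almost surely, with no control on the constants.
\begin{itemize}
\item[(L1)] A fixed countable subset of $C_c^\infty(\Rd)$ is dense in $\Wloc$ for convergence on bounded sets. Hence the inequalities that we require ``for all $u$'' define measurable events.
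\item[(L2)] For every $L$ there is $N$ such that for all $u\in\Wloc$
\[
\inf_c\int_{\bP\cap B_L}|u-c|^p\le N\int_{\bP\cap B_N}|\nabla u|^p .
\]
Indeed, $\bP\cap B_L$ lies in a connected union of finitely many bounded Lipschitz subdomains of $\bP$.
\item[(L3)] If $g$ is bounded, solutions of \eqref{eq:pde} are bounded on $\bP\cap B'$ for every ball $B'\Subset B$. This is the De Giorgi--Moser estimate after reflection in Lipschitz charts.
\end{itemize}
Functions given only on a ball are made global by a cut-off, without further comment.

\subsection{Stationary Functions and Currents}

Let $f\in L^s(\Omega)$, $1\le s<\infty$. By the ergodic theorem, almost surely $f(\cdot/\eps)\rightharpoonup\E f$ in $L^s_{\rm loc}(\Rd)$ \cite[Section 7.1]{JKO}. We apply this to countably many functions. Moreover $\eta_L*f\to\E f$ in $L^s(\Omega)$ as $L\to\infty$, and $\sup_L|\eta_L*f|\in L^s(\Omega)$ if $s>1$, by Wiener's mean and dominated ergodic theorems. The space $\cW^p$ is a Banach space and is stable under truncation, so its bounded elements are dense.

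\begin{lem}\label{lem:transfer}
Let $j\in L^{p'}(\bP;\Rd)$ and $g\in L^{p'}(\bP)$ satisfy $\av{j\cdot\nabla\psi+g\psi}\ge0$ for all $0\le\psi\in\cW^p$. Then almost surely $\int_\bP(j\cdot\nabla\varphi+g\varphi)\ge0$ for all $0\le\varphi\in W^{1,p}(\bP)$ with bounded support.
\end{lem}

\begin{proof}
For $0\le a\in L^\infty(\Omega)$ and $0\le\varphi\in C_c^\infty(\Rd)$ take $\psi(\omega)=\int a(\tau_{-y}\omega)\varphi(y)\,dy$. By stationarity, $\E\big[a\int_\bP(j\cdot\nabla\varphi+g\varphi)\big]\ge0$. Since $a$ is arbitrary, the claim follows from (L1).
\end{proof}

\begin{lem}\label{lem:current}
$\bP$ is $p$-conducting if and only if there are $j_1,\dots,j_d\in L^{p'}(\Omega;\Rd)$ which vanish outside $\bP$, have $\E j_i=e_i$, and almost surely satisfy $\diver j_i=0$ in $\Rd$. In this case $\diver(uj_i)=j_i\cdot\nabla u$ in $\Rd$ for all $u\in\Wloc$.
\end{lem}

\begin{proof}
If $\Rd\cap\cV^p=\{0\}$, the Hahn--Banach theorem gives $j_i\in L^{p'}(\bP;\Rd)$ that annihilates $\cV^p$ and has $\av{j_i}=e_i$. Lemma \ref{lem:transfer} for $\pm j_i$ gives $\diver j_i=0$. The product rule follows from (L1).

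Conversely, let the $j_i$ be given and let $\psi\in\cW^p$ be bounded. Test $\diver(\psi j_i)=j_i\cdot\nabla\psi$ with $\eta_R$ and let $R\to\infty$. This gives $\av{j_i\cdot\nabla\psi}=0$, and so $|\xi_i|\le\|j_i\|_{L^{p'}}\,a_p(\xi)^{1/p}$.
\end{proof}

\section{Poincar\'e Inequalities on Large Subsets}\label{sec:poi}

In this section $\bP$ is $p$-conducting. For $B=B_R(z)$ we use the seminorm
\[
\cE_B(u)=R\Big(R^{-d}\int_{\bP\cap B_{2R}(z)}|\nabla u|^p\Big)^{1/p} .
\]
A statement holds \emph{on all large balls} if, for almost every $\omega$ and every $\lambda$, there is $R_0$ such that it holds for all $B_R(z)$ with $R\ge R_0$ and $|z|\le\lambda R$.

\subsection{Bounded Functions}

\begin{lem}\label{lem:bounded}
There is $C_1$ such that for every $\delta>0$, on all large balls $B=B_R(z)$, every $u\in\Wloc$ with $0\le u\le1$ satisfies
\[
\inf_c R^{-d}\int_{\bP\cap B}|u-c|\le C_1\cE_B(u)+\delta .
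\]
\end{lem}

\begin{proof}
Take balls $B_{R_n}(z_n)$ with $\eps=\eps_n=1/R_n\to0$ and $z_n/R_n$ bounded, and functions $0\le u_n\le1$. Rescale the balls to $B_1$, and write $\bP_n$, $j_i^n$, $u_n$ for the rescaled objects. The seminorm becomes $\cE_n=\|\nabla u_n\|_{L^p(\bP_n\cap B_2)}$. The left side of the claim is at most $|B_1|$, so we may assume that $\cE_n$ is bounded. Fix $L\in\mathbb N$ and put $\gamma_L=\sum_i\|\eta_L*j_i-e_i\|_{L^{p'}(\Omega)}$. Since $\gamma_L\to0$ as $L\to\infty$, it suffices to prove
\begin{equation}\label{eq:goal}
\inf_c\int_{\bP_n\cap B_1}|u_n-c|\le C(\cE_n+\gamma_L)+o(1)\qquad(n\to\infty)
\end{equation}
with $C$ independent of $L$.

\emph{Step 1: $u_n$ is almost constant on the microscopic scale.} Let $c_n(x)\in[0,1]$ be the mean of $u_n$ over $\bP_n\cap B_{\eps L}(x)$, or $0$ if this set is empty. Let
\[
d_n(x)=\Big(\int_{\bP_n}\eta_{\eps L}(x-y)|u_n(y)-c_n(x)|^p\,dy\Big)^{1/p}\le1 .
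\]
Let $Y_N$ be the stationary set of centres around which (L2) holds with the constants $L,N$. On the rescaled copy of $Y_N$ we have $d_n(x)^p\le C_{L,N}\,\eps^{p-d}\int_{\bP_n\cap B_{\eps N}(x)}|\nabla u_n|^p$. So the integral of $d_n^p$ over this part of $B_{3/2}$ is at most $C_{L,N}\eps^p\cE_n^p\to0$. The measure of the remaining part tends to $|B_{3/2}|(1-\P(Y_N))$, and $\P(Y_N)\to1$ as $N\to\infty$. Hence $d_n\to0$ in $L^m(B_{3/2})$ for all $m<\infty$.

\emph{Step 2: an equation for $c_n$.} Write $\eta_{\eps L}*(u_nj_i^n)=c_ne_i+E_i^n$. By H\"older's inequality,
\[
|E_i^n|\le|\eta_{\eps L}*j_i^n-e_i|+d_n\,\big(\eta_{\eps L}*|j_i^n|^{p'}\big)^{1/p'} .
\]
Fix $1<s<\min\{p',d/(d-1)\}$. Step 1 and the ergodic theorem give $\|E_i^n\|_{L^s(B_{3/2})}\le C\gamma_L+o(1)$. By Lemma \ref{lem:current},
\[
\partial_ic_n=\eta_{\eps L}*(j_i^n\cdot\nabla u_n)-\diver E_i^n\qquad\text{in }B_{3/2} .
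\]
For large $n$ the first term has norm at most $C\cE_n$ in $L^1(B_{3/2})$, and this space embeds in $W^{-1,s}(B_{3/2})$. We apply the Ne\v cas inequality $\|f-\bar f\|_{L^s}\le C\|\nabla f\|_{W^{-1,s}}$ on a ball, where $\bar f$ is the mean; it is dual to Bogovski\u\i's estimate \cite[Section III.3]{Gal}. This yields $\|c_n-\bar c_n\|_{L^s(B_{3/2})}\le C(\cE_n+\gamma_L)+o(1)$. Finally,
\[
\int_{\bP_n\cap B_1}|u_n-\bar c_n|\le\int_{B_{3/2}}\big(d_n+|c_n-\bar c_n|\big),
\]
which proves \eqref{eq:goal}.
\end{proof}

\subsection{Regular Balls}

The error $\delta$ in Lemma \ref{lem:bounded} comes from an exceptional set that depends on $u$. We now find one exceptional set for all $u$.

\begin{defn}
Let $\delta_0=4^{-d-2}\theta$. A ball $B=B_R(z)$ is \emph{regular} with constant $C_2$ if $|\bP\cap B_{R/2}(z)|\ge\frac\theta2|B_{R/2}|$ and there is a set $S\subset\bP\cap B$ with $|(\bP\cap B)\setminus S|\le\delta_0|B|$ and
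\begin{equation}\label{eq:regular}
\inf_c\int_S|u-c|\le C_2|B|\,\cE_B(u)\qquad\text{for all }u\in\Wloc .
\end{equation}
\end{defn}

\begin{lem}\label{lem:regular}
There is a deterministic $C_2$ such that all large balls are regular.
\end{lem}

\begin{proof}
The volume condition follows from the ergodic theorem. Put $\delta=\delta_0|B_1|/32$, and let $B$ satisfy the volume condition and the conclusion of Lemma \ref{lem:bounded}. Write $X=\bP\cap B$, $\nu=R^{-d}dx|_X$ and $\cE=\cE_B$.

Let $u$ have median $0$ on $X$ and let $\sigma>0$. The function $v=\min\{u_+/\sigma,1\}$ vanishes on half of $X$ and equals $1$ on $\{u\ge\sigma\}$. So $\int|v-c|\,d\nu\ge\nu(u\ge\sigma)$ for every $c$. Applying Lemma \ref{lem:bounded} to $v$, and arguing in the same way for $-u$, we get
\begin{equation}\label{eq:weak}
\nu(|u|\ge\sigma)\le2C_1\cE(u)/\sigma+2\delta .
\end{equation}

Let $t=\min\{p,2\}$ and let $\vartheta>0$ be fixed below. Call $E\subset X$ \emph{weak} if $\nu(E)>0$ and there is $u$ with median $0$ such that $|u|>1$ on $E$ and $\cE(u)^t\le\vartheta\nu(E)$. Let $E_1,\dots,E_m$ be disjoint weak sets with functions $u_1,\dots,u_m$. Put $w=\sum_i\epsilon_iu_i$ with independent uniform signs $\epsilon_i$. Since $L^p$ has Rademacher type $t$,
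\[
\E_\epsilon\,\cE(w)\le C\Big(\sum_i\cE(u_i)^t\Big)^{1/t}\le C\vartheta^{1/t} .
\]
If $x\in E_i$, then $|u_i(x)-u_i(y)|>1$ for at least half of all $y\in X$. For each such pair, $|w(x)-w(y)|>1$ with probability at least $1/2$. We combine this with \eqref{eq:weak} for $w$ minus its median and $\sigma=1/2$:
\[
\frac14\nu(X)\sum_i\nu(E_i)\le\E_\epsilon\,(\nu\otimes\nu)\{|w(x)-w(y)|>1\}\le2\nu(X)\big(4C_1\E_\epsilon\,\cE(w)+2\delta\big).
\]
So $\sum_i\nu(E_i)\le C\vartheta^{1/t}+16\delta\le\delta_0|B_1|$ for a small deterministic $\vartheta$.

Take a maximal family of disjoint weak sets. It is countable. Let $S$ be the complement of its union in $X$, so that $|X\setminus S|\le\delta_0|B|$. If $u$ has median $0$, the set $S\cap\{|u|>\sigma\}$ is not weak. Testing with $u/\sigma$ gives $\nu(S\cap\{|u|>\sigma\})\le\vartheta^{-1}(\cE(u)/\sigma)^t$. Since $t>1$ and $\nu(S)\le|B_1|$, integration in $\sigma$ yields \eqref{eq:regular}.
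\end{proof}

Write $u_S$ for the mean of $u$ over $S$. Let $B=B_R(z)$ and $B'=B_{R'}(z')$ be regular, with sets $S,S'$, and suppose $R\le R'\le2R$ and $|z-z'|\le R/2$. Both balls contain $B_{R/2}(z)$, so $|S\cap S'|\ge2^{-d-2}\theta|B|$. Averaging over $S\cap S'$ gives
\begin{equation}\label{eq:neighbors}
|u_S-u_{S'}|\le C\big(\cE_B(u)+\cE_{B'}(u)\big).
\end{equation}

\section{Construction of the Extension Operators}\label{sec:ext}

\subsection{The Minimal Radius}

Let $\bP$ be $p$-conducting. For each dyadic $R$, the pairs $(\omega,S)$ that witness the regularity of $B_R(0)$ form a measurable set, by (L1). Here $S$ ranges over the Polish space of measurable subsets of $B_R$ modulo null sets. By the measurable projection and selection theorems \cite[Chapter III]{CV}, after discarding a null set, regularity of $B_R(0)$ is an event on which a witness $S_R(\omega)$ can be chosen measurably. For $B_R(z)$ we use $z+S_R(\tau_z\omega)$. Almost surely the discarded set affects only a Lebesgue null set of centres.

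Define
\[
\rho(x)=\max\Big\{1,\ \sup_{R\text{ dyadic}}\ \esssup_{z:\ B_R(z)\text{ not regular}}\Big(2R-\frac{|x-z|}{10}\Big)\Big\} .
\]
Let $\gamma>0$. If $2R-|x-z|/10\ge\gamma(1+|x|)$, then $|z|\le(2/\gamma+20)R$. By Lemma \ref{lem:regular}, irregular balls of this kind have radius at most some $R_\gamma(\omega)$. Hence $\rho(x)\le\gamma(1+|x|)+2R_\gamma+1$. So $\rho$ is finite, stationary and $\frac1{10}$-Lipschitz, and $\sup_{B_R}\rho=o(R)$.

Let $R(z)$ be the dyadic number in $[\rho(z),2\rho(z))$. At a density point $z$ of the set of irregular centres for a radius $R$ we have $\rho(z)\ge2R$. Therefore $B_{R(z)}(z)$ is regular for almost every $z$. Let $S(z)$ be its selected subset.

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:ext}, (i)$\Rightarrow$(ii)]
\emph{Step 1: an averaging operator.} Let
\[
k(x,z)=c_d\,\rho(x)^{-d}\Big(1-\frac{16|x-z|}{\rho(x)}\Big)_+,\qquad \cM u(x)=\int k(x,z)\,u_{S(z)}\,dz,
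\]
with $c_d$ such that $\int k(x,z)\,dz=1$. Then $\cM u$ is locally Lipschitz, $|\nabla_xk|\le C\rho(x)^{-d-1}$, and $\int\nabla_xk\,dz=0$.

If $z,z'$ lie within $\rho(x)/16$ of $x$, the balls $B_{R(z)}(z)$ and $B_{R(z')}(z')$ satisfy the hypotheses of \eqref{eq:neighbors}. Their radii are comparable to $\rho(x)$, and their doubles lie in $B_{5\rho(x)}(x)$. Together with $|S(z)|\ge c\rho(x)^d$ this gives
\begin{equation}\label{eq:M}
|\nabla\cM u(x)|^p\le\frac C{\rho(x)^d}\int_{\bP\cap B_{5\rho(x)}(x)}|\nabla u|^p,\qquad
|\cM u(x)|^p\le\frac C{\rho(x)^d}\int_{\bP\cap B_{5\rho(x)}(x)}|u|^p .
\end{equation}
If $|x-y|<5\rho(x)$, then $\rho(x)/2\le\rho(y)\le3\rho(x)/2$. Hence
\[
\int\rho(x)^{-d}\,\one\{|x-y|<5\rho(x)\}\,dx\le C\qquad\text{for every }y .
\]
By Fubini's theorem, $\cM$ satisfies \eqref{eq:ext} with $5\rho$ in place of $\fr$.

\emph{Step 2: restoring $u$ on a large set.} For $N\in\mathbb N$ let $Z_N$ be the stationary set of all $x$ such that
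\[
\inf_c\int_{\bP\cap B_{5\rho(x)+2}(x)}|u-c|^p\le N\int_{\bP\cap B_N(x)}|\nabla u|^p\qquad\text{for all }u .
\]
By (L2), $Z_N\uparrow\Rd$. Since $\cM$ preserves constants and $\rho\ge1$, the second bound in \eqref{eq:M} gives
\begin{equation}\label{eq:local}
\int_{\bP\cap B_1(x)}|u-\cM u|^p\le CN\int_{\bP\cap B_N(x)}|\nabla u|^p\qquad\text{for }x\in Z_N .
\end{equation}
Define
\[
\zeta(y)=\min\Big\{1,\ \big(N\dist(y,\Rd\setminus\bP)-1\big)_+,\ \big(N|Z_N\cap B_1(y)|-1\big)_+\Big\},\qquad\bG=\{\zeta=1\} .
\]
The function $\zeta$ is stationary, $CN$-Lipschitz and supported in $\bP$. Moreover $\P(\bG)\to\theta$ as $N\to\infty$. Fix $N$ with $\P(\bP\setminus\bG)\le\delta$ and set
\[
\cU u=\zeta u+(1-\zeta)\cM u,\qquad\fr=5\rho+N+1 .
\]
The first two properties in (ii) and the bound on $\cU u$ are now clear. For the gradient,
\[
|\nabla\cU u|\le|\nabla\cM u|+\zeta|\nabla u|+CN\one_{\{\zeta>0\}}|u-\cM u| .
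\]
On $\{\zeta>0\}$ we have $|Z_N\cap B_1(y)|\ge1/N$. Integrating \eqref{eq:local} over the points $x\in Z_N$ within distance $1$ of $U$ therefore gives $\int_{U\cap\{\zeta>0\}}|u-\cM u|^p\le C_N\int_{\bP\cap U^*}|\nabla u|^p$. This proves \eqref{eq:ext}.
\end{proof}

\subsection{Necessity}

\begin{proof}[Proof of Theorem \ref{thm:ext}, (ii)$\Rightarrow$(iii)$\Rightarrow$(i)]
For the first implication take $\delta<\theta$ and $v=\cU_\eps u$.

Assume (iii), and suppose $a_p(\xi)=0$ with $|\xi|=1$. For $m\in\mathbb N$ choose a bounded $\psi\in\cW^p$ with $\av{|\xi+\nabla\psi|^p}\le m^{-p}$, and put
\[
u_\eps(x)=m^{-1}\eta(x)\sin\big(m\,\xi\cdot x+m\eps\psi(x/\eps)\big),\qquad u^m(x)=m^{-1}\eta(x)\sin(m\,\xi\cdot x).
\]
Then $\limsup_{\eps\to0}\|\nabla u_\eps\|_{L^p(\eps\bP)}\le C/m$, and $u_\eps-u^m\to0$ uniformly on $\eps\bP$. The functions $v_\eps$ from (iii) are bounded on $\eps\bG\cap B_1$, whose measure is bounded below. So they are bounded in $W^{1,1}(B_1)$, and a subsequence converges in $L^1$. The limit is $u^m$, because $\one_{\eps\bG}\rightharpoonup\P(\bG)>0$. Thus $\|\nabla u^m\|_{L^1}\le C(\omega)/m$. But $\|\nabla u^m\|_{L^1}\to2/\pi$ as $m\to\infty$, a contradiction.
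\end{proof}

\subsection{Two Consequences}

From now on, when $\bP$ is $p$-conducting, $\bG$ and $\cU$ are those of Theorem \ref{thm:ext}(ii) for $\delta=\theta/3$. If $u$ vanishes outside $B_K$, then $\cU_\eps u$ vanishes outside $B_{2K}$ for all small $\eps$, because $\fr$ is sublinear.

\begin{lem}\label{lem:comp}
Almost surely the following holds. Let $\eps_n\to0$, and let $u_n\in W^{1,p}(\eps_n\bP)$ vanish outside $B_K$ and have bounded $\|\nabla u_n\|_{L^p}$. Then along a subsequence $\one_{\eps_n\bP}(u_n-\bar u)\to0$ in measure, for some $\bar u\in W^{1,p}(\Rd)$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:ext}(ii) with $\delta=\theta/m$, $m\ge3$. By Rellich's theorem, along a diagonal subsequence the extensions converge in $L^p$ for each $m$. The limits coincide, since any two of the sets $\bG$ intersect with positive probability. Now let $m\to\infty$.
\end{proof}

\begin{lem}\label{lem:mean}
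Let $u\in\Wloc$ have a stationary gradient in $\xi+\cV^p$. Then $u-\cU u$ and $\nabla\cU u$ are stationary, $\nabla\cU u\in L^p(\Omega)$, and $\E\nabla\cU u=\xi$.
\end{lem}

\begin{proof}
As $\bP$ is connected, $u(\cdot+z,\omega)-u(\cdot,\tau_z\omega)$ is constant. Since $\cU$ commutes with shifts and preserves constants, stationarity follows. Taking $U=B_R$ in \eqref{eq:ext} and letting $R\to\infty$ gives $\E|\nabla\cU u|^p\le C\av{|\nabla u|^p}$. By linearity and density it remains to treat $u=\xi\cdot x+\psi$ with $\psi$ bounded. In that case $|\cU u-\xi\cdot x|\le|\xi|\fr+\|\psi\|_\infty$. So $\eps\,\cU u(x/\eps)\to\xi\cdot x$ locally uniformly, and $\E\nabla\cU u=\xi$.
\end{proof}

\section{A Quadratic Barrier}\label{sec:barrier}

In this section and the next, $p=2$ and $\bP$ is $2$-conducting.

\subsection{Harmonic Coordinates}

Subtract from $e_i$ its orthogonal projection onto $\cV^2$. By (L2), the result is almost surely the gradient of a function $\Phi_i\in\Hloc$, which is unique up to a constant. We fix the constant in any way. By Lemma \ref{lem:transfer} and (L3), $\Phi_i$ is harmonic and locally bounded. The matrix $A$ with $Ae_i=\av{\nabla\Phi_i}$ is symmetric and positive definite.

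We do not know that $\Phi(x)-x$ is sublinear at every point. It is enough to bound the failure by a stationary function of finite energy.

\begin{lem}\label{lem:f}
There is a stationary $f\ge1$ with realizations in $\Hloc$ and $\av{|\nabla f|^2}<\infty$ such that almost surely
\begin{equation}\label{eq:f}
|\Phi(x)-x|\le f(x)+\tfrac12|x|+C_0(\omega)\qquad\text{on }\bP .
\end{equation}
Moreover, $r^{-1}\cU\Phi(r\,\cdot)$ converges to the identity in $L^2_{\rm loc}(\Rd)$ as $r\to\infty$.
\end{lem}

\begin{proof}
Let $\Phi^R=\eta_R*\cU\Phi$. By Lemma \ref{lem:mean}, the ergodic theorem and Rellich's theorem, $R^{-1}(\cU\Phi(R\,\cdot)-\Phi^R(0))$ converges to the identity in $L^2_{\rm loc}$. Testing with $\eta_{1/2}$ gives $\Phi^{R/2}(0)-\Phi^R(0)=o(R)$. Summing over dyadic scales gives $\Phi^R(0)=o(R)$. This proves the last assertion, and also
\begin{equation}\label{eq:PhiR}
\sup_{|x|\le R}|\Phi^R(x)-x|=o(R).
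\end{equation}
Define on $\bP$
\[
f=1+\sup_{R\text{ dyadic}}\big(|\Phi-\Phi^R|-R/8\big)_+ .
\]
This function is stationary by Lemma \ref{lem:mean}. On a bounded set only finitely many terms are nonzero, by \eqref{eq:PhiR}. So $f\in\Hloc$ and
\[
|\nabla f|\le|\nabla\Phi|+\sup_R|\eta_R*\nabla\cU\Phi| .
\]
The right side is square integrable by the dominated ergodic theorem, because $\nabla\cU\Phi\in L^2(\Omega)$. For large $|x|$, choose the dyadic $R\in[|x|,2|x|)$ and use \eqref{eq:PhiR} to get \eqref{eq:f}. For bounded $|x|$, increase $C_0$.
\end{proof}

\subsection{A Stationary Obstacle Problem}

\begin{lem}\label{lem:sand}
Let $H=1+2|\nabla\Phi|^2$. There are a constant $M_0$ and a stationary $v$ with $f^2\le v<\infty$ on $\bP$ and $v\wedge t\in\cW^2$ for all $t>0$, such that almost surely
\begin{equation}\label{eq:super}
\int_\bP\nabla(v\wedge t)\cdot\nabla\varphi\ge\int_\bP(H-M_0\one_\bG)\varphi
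\end{equation}
for all $t$ and all bounded $0\le\varphi\in H^1(\bP)$ that have bounded support and vanish on $\{v\ge t\}$.
\end{lem}

\begin{proof}
Put $M_0=2\av{H+4|\nabla f|^2}/\P(\bG)$. For $T\in\mathbb N$ let $f_T=f\wedge T$ and $H_T=H\wedge T$. Let $v_T$ minimize
\[
\big\langle\tfrac12|\nabla v|^2+\tfrac1{2T}v^2+(M_0\one_\bG-H_T)v\big\rangle
\]
over the closed convex set $\{v\in\cW^2:v\ge f_T^2\}$. Then
\[
\mathcal B_T(\psi):=\big\langle\nabla v_T\cdot\nabla\psi+(v_T/T+M_0\one_\bG-H_T)\psi\big\rangle\ge0\qquad\text{whenever }v_T+\psi\ge f_T^2 .
\]

\emph{Step 1: monotonicity.} For $T<T'$ and $\psi=(v_T-v_{T'})_+$ we have $\mathcal B_T(\psi)\le0\le\mathcal B_{T'}(\psi)$. Subtracting gives $\av{|\nabla\psi|^2+\psi^2/T}\le0$. So $v_T$ increases to a limit $v\in[f^2,\infty]$.

\emph{Step 2: $v$ is finite with positive probability.} Let $\psi=\min\{1,v_T/f_T^2-1\}$. Since $f_T\ge1$, we have $0\le\psi\le v_T-f_T^2$, and so $\mathcal B_T(\psi)\le0$. On $\{v_T<2f_T^2\}$,
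\[
\nabla v_T\cdot\nabla\psi\ge\frac{|\nabla v_T|^2}{f_T^2}-4\frac{|\nabla v_T|}{f_T}|\nabla f_T|\ge-4|\nabla f|^2 .
\]
Elsewhere $\psi=1$ and $\nabla\psi=0$. Therefore $M_0\,\P(\bG\cap\{v_T\ge2f_T^2\})\le\av{H+4|\nabla f|^2}$. By monotonicity, $\P(\bG\cap\{v\le2f^2\})\ge\P(\bG)/2$.

\emph{Step 3: $v$ is finite.} Taking $\psi=(t-v_T)_+$ gives
\begin{equation}\label{eq:trunc}
\av{|\nabla(v_T\wedge t)|^2}\le t(M_0+t/T).
\end{equation}
So $v\wedge t\in\cW^2$ and $\av{|\nabla(v\wedge t)|^2}\le M_0t$. As $t\to\infty$, the functions $(v\wedge t)/t$ converge to $\one_{\{v=\infty\}}$ and their gradients converge to $0$. Hence this indicator is constant on the connected set $\bP(\omega)$. By ergodicity the constant is deterministic, and by Step 2 it is $0$.

\emph{Step 4: the inequality.} Let $\varphi$ be as in the statement. We may enlarge $t$ to an integer. The function $\varphi$ vanishes on $\{v_T\ge t\}$, so Lemma \ref{lem:transfer} gives
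\[
\int_\bP\nabla(v_T\wedge t)\cdot\nabla\varphi\ge\int_\bP(H_T-M_0\one_\bG-t/T)\varphi .
\]
By \eqref{eq:trunc} and Fatou's lemma, almost surely for every $R$ a subsequence of $v_T\wedge t$ is bounded in $H^1(\bP\cap B_R)$. It converges weakly to $v\wedge t$, and \eqref{eq:super} follows.
\end{proof}

\begin{thm}[Barrier]\label{thm:barrier}
Let $\cX=\sqrt v$, $M=12M_0$, $\Psi=12(|\Phi|^2+v+C_0^2)$ and $\fd=\sqrt\Psi$. Almost surely, with an absolute constant $C_3\ge1$,
\begin{equation}\label{eq:d}
\max\{|x|,|\Phi(x)|,\cX(x)\}\le\fd(x)\le C_3\big(|x|+\cX(x)+C_0\big).
\end{equation}
Moreover $\Psi\wedge t\in\Hloc$ for all $t$, and
\begin{equation}\label{eq:barrier}
\int_\bP\nabla(\Psi\wedge t)\cdot\nabla\varphi\ge\int_\bP(1-M\one_\bG)\varphi
\end{equation}
for all bounded $0\le\varphi\in H^1(\bP)$ that have bounded support and vanish on $\{\Psi\ge t\}$.
\end{thm}

\begin{proof}
By \eqref{eq:f}, $|x|\le2(|\Phi|+f+C_0)$ and $|\Phi|\le2|x|+f+C_0$. As $f\le\cX$, this gives \eqref{eq:d}. Testing the equation of $\Phi_i$ with $\Phi_i\varphi$ gives $\int\nabla|\Phi|^2\cdot\nabla\varphi=-2\int|\nabla\Phi|^2\varphi$. Add this to \eqref{eq:super} and multiply by $12$.
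\end{proof}

\section{Large-Scale Regularity}\label{sec:reg}

Fix $\kappa\in(1,2)$. A \emph{corrected affine function} is a function $\ell=c+\xi\cdot\Phi$, and we write $\|\ell\|_r=|c|+r|\xi|$. By \eqref{eq:d}, $|\ell|\le\|\ell\|_r(1+\fd/r)$.

Since $\cX$ is stationary and finite, \eqref{eq:d} and Lemma \ref{lem:f} give, as $r\to\infty$ and locally in measure in the variable $x$,
\begin{equation}\label{eq:asym}
\Big(\frac{\fd(rx)}r-C_3|x|\Big)_+\to0\ \text{ on }r^{-1}\bP,\qquad\frac{\Phi(rx)}r-x\to0\ \text{ on }r^{-1}\bG .
\end{equation}
So $\{\fd\le r\}$ contains $\bG\cap B_{r/(2C_3)}$ up to a set of measure $o(r^d)$. A limit in the finite-dimensional space of coefficients now shows that, for all large $r$,
\begin{equation}\label{eq:norm}
\|\ell\|_r\le C\|\ell\|_{L^\infty(\{\fd\le r\})}\qquad\text{for all corrected affine }\ell .
\end{equation}

\subsection{The Resolvent on the Good Set}

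Let $r,K\ge1$, and let $V$ be the space of functions in $H^1(\bP)$ that vanish outside $B_{Kr}$. For bounded $h$ define $W=\cR_Kh\in V$ by
\[
\int_\bP\nabla W\cdot\nabla\varphi+r^{-2}\int_\bG W\varphi=r^{-2}\int_\bG h\varphi\qquad\text{for all }\varphi\in V .
\]
The form is coercive by (L2). An element of $V$ with zero gradient vanishes, because $\bP$ is connected and unbounded. Testing with $W_-$ and $(W-1)_+$ therefore shows that $0\le h\le1$ implies $0\le\cR_Kh\le1$.

\begin{lem}[Approximate mean value property]\label{lem:mv}
Let $w$ solve \eqref{eq:pde} in $B_{2Kr}$ with
\begin{equation}\label{eq:hyp}
|w|\le(1+\fd/r)^\kappa,\qquad|g|\le K^{\kappa-2}r^{-2} .
\end{equation}
Then $|w-\cR_K(w\one_{\{\fd\le Kr\}})|\le4K^{\kappa-2}(M+\fd^2/r^2)$ on $\bP\cap B_{Kr}$.
\end{lem}

\begin{proof}
Let $z=w-\cR_K(w\one_{\{\fd\le Kr\}})$, $\beta=4K^{\kappa-2}$ and $b=\beta(M+\Psi/r^2)$. On $\{\fd\ge Kr\}$ we have $|w|\le\beta\Psi/r^2$. This set contains $\bP\setminus B_{Kr}$, by \eqref{eq:d}, so $z\le b$ outside $B_{Kr}$.

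By (L3), $z$ is bounded on $\bP\cap B_{3Kr/2}$. So $\varphi=(z-b)_+$ is bounded and vanishes on $\{\Psi\ge t\}$ for some $t$. In particular, $\varphi$ is unchanged if $\Psi$ is replaced by $\Psi\wedge t$, and $\varphi\in V$. Tested with $\varphi$, the equation for $z$ and \eqref{eq:barrier} read
\begin{align*}
-\Delta z+r^{-2}\one_\bG z&=g+r^{-2}\one_\bG\one_{\{\fd>Kr\}}w\le\beta r^{-2}(1+\one_\bG\Psi/r^2),\\
-\Delta b+r^{-2}\one_\bG b&\ge\beta r^{-2}(1+\one_\bG\Psi/r^2).
\end{align*}
Subtracting gives $\int_\bP|\nabla\varphi|^2\le0$, so $\varphi=0$. The same argument applies to $-w$.
\end{proof}

\begin{lem}[Small sets]\label{lem:small}
There is $\gamma>0$ such that, almost surely, for every $K$, all large $r$ and all $E\subset\bG\cap B_{Kr}$, we have $\cR_K\one_E\le C_K(r^{-d}|E|)^\gamma$ on $\bP$.
\end{lem}

\begin{proof}
Rescale by $1/r$, keeping the notation, and put $s=2d/(d-1)>2$. For $\varphi\in V$ the extension $\cU_{1/r}\varphi$ vanishes outside $B_{2K}$. So \eqref{eq:ext} and Sobolev's inequality give $\|\varphi\|_{L^s(\bG)}\le C_K\|\nabla\varphi\|_{L^2(\bP)}$.

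Let $W=\cR_K\one_E$ and $A_m=\bG\cap\{W>m\}$ for $m\ge0$. Testing with $(W-m)_+$ yields
\begin{equation}\label{eq:stamp}
\|\nabla(W-m)_+\|_{L^2(\bP)}\le C_K|E\cap A_m|^{1/s'} .
\end{equation}
Hence $(m'-m)^s|A_{m'}|\le C_K|E|^{s\gamma}|A_m|^{s-1-s\gamma}$ for $m'>m$. Choose $\gamma$ with $s-1-s\gamma>1$. Since $|A_0|\le|B_K|$, Stampacchia's lemma \cite[Lemma II.B.1]{KS} gives $|A_m|=0$ for $m=C_K|E|^\gamma$. By \eqref{eq:stamp}, $(W-m)_+$ then vanishes on all of $\bP$.
\end{proof}

\begin{lem}[Homogenization]\label{lem:hom}
Almost surely the following holds. Let $\eps_n\to0$ and $\bP_n=\eps_n\bP$. Let $W_n\in H^1(\bP_n)$ vanish outside $B_K$ and solve $-\Delta W_n=F_n$ in $\bP_n\cap B_K$ with the Neumann condition on $\partial\bP_n$. Suppose that $\|W_n\|_\infty$, $\|\nabla W_n\|_2$ and $\|F_n\|_\infty$ are bounded. Then along a subsequence $\one_{\bP_n}(W_n-\bar W)\to0$ in $L^2$ and $\one_{\bP_n}F_n\rightharpoonup F$, where $\bar W\in H^1(\Rd)$ and $-\diver A\nabla\bar W=F$ in $B_K$.
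\end{lem}

\begin{proof}
This is the usual oscillating test function argument. Lemma \ref{lem:comp} provides $\bar W$, and the convergence is in $L^2$ since $W_n$ is bounded. We may assume $q_n=\one_{\bP_n}\nabla W_n\rightharpoonup q$, so that $-\diver q=F$. Let $\varphi\in C_c^\infty(B_K)$ and $J_n=(\one_\bP\nabla\Phi_i)(\cdot/\eps_n)\rightharpoonup Ae_i$. As $\Phi_i$ is harmonic,
\[
\int\varphi\,J_n\cdot q_n=-\int W_nJ_n\cdot\nabla\varphi\ \longrightarrow\ \int\varphi\,Ae_i\cdot\nabla\bar W .
\]
For bounded $\psi\in\cW^2$, testing the equation with $\eps_n\varphi\,\psi(\cdot/\eps_n)$ gives $\int\varphi\,\nabla\psi(\cdot/\eps_n)\cdot q_n\to0$. Since $\nabla\Phi_i-e_i$ is a limit in $L^2(\bP)$ of such gradients, it follows that $\int\varphi\,J_n\cdot q_n\to\int\varphi\,e_i\cdot q$. Thus $q=A\nabla\bar W$.
\end{proof}

\subsection{Improvement of Flatness}

\begin{lem}\label{lem:flat}
For every $\sigma>0$ there is a deterministic $K$ such that almost surely, for all large $r$, the following holds. If $w$ solves \eqref{eq:pde} in $B_{2Kr}$ and satisfies \eqref{eq:hyp}, then there is a corrected affine $\ell$ with $|w-\ell|\le\sigma$ on $\{\fd\le r\}$.
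\end{lem}

\begin{proof}
We will choose deterministic numbers $K_1$, $L$, $K$ in this order, subject to
\[
K_1\ge1,\qquad L\ge2K_1,\qquad K\ge2C_3L,\qquad K^{\kappa-2}L^4\le L^{\kappa-2} .
\]
The constants $C$ below do not depend on them. It suffices to show that for any $r_n\to\infty$ and any admissible $w_n$, the conclusion holds along a subsequence.

\emph{Step 1: the limit.} Let $W_n=\cR_K(w_n\one_{\{\fd\le Kr_n\}})$. In the variable $x/r_n$, the function $W_n$ satisfies the hypotheses of Lemma \ref{lem:hom} with
\[
F_n=\one_\bG\big(w_n\one_{\{\fd\le Kr_n\}}-W_n\big),\qquad|W_n|\le(1+K)^\kappa .
\]
Pass to a subsequence with limits $\bar W$ and $F$. By \eqref{eq:asym} and Lemma \ref{lem:mv}, outside a set of vanishing measure in the rescaled $\bP\cap B_L$, we have $\fd\le Kr_n$ and
\begin{equation}\label{eq:close}
|w_n-W_n|\le CK^{\kappa-2}L^2,\qquad|w_n|\le C(1+|x|)^\kappa .
\end{equation}
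Hence $|F|\le CK^{\kappa-2}L^2$ and $|\bar W|\le C(1+|x|)^\kappa$ in $B_L$.

\emph{Step 2: the limit is almost affine.} Let $\bar h$ solve $\diver A\nabla\bar h=0$ in $B_L$ with the boundary values of $\bar W$. By the maximum principle, $|\bar W-\bar h|\le CK^{\kappa-2}L^4\le CL^{\kappa-2}$. So $|\bar h|\le C(1+|x|)^\kappa$. Interior estimates give
\[
|\bar h(0)|+|\nabla\bar h(0)|\le C,\qquad|\nabla^2\bar h|\le CL^{\kappa-2}\ \text{ in }B_{L/2} .
\]
Put $\ell_n=\bar h(0)+\nabla\bar h(0)\cdot\Phi/r_n$. Then $|w_n-\ell_n|\le C_4(1+\fd/r_n)^\kappa$, where $C_4\ge1$ does not depend on $K_1,L,K$. By \eqref{eq:asym} and \eqref{eq:close}, we have $|w_n-\ell_n|\le CK_1^2L^{\kappa-2}$ on $\bG\cap B_{K_1r_n}$, outside a set $E_n$ of measure $o(r_n^d)$.

\emph{Step 3: from small in measure to small everywhere.} The function $(w_n-\ell_n)/C_4$ satisfies \eqref{eq:hyp} with $K_1$ in place of $K$. By Lemma \ref{lem:mv}, on $\{\fd\le r_n\}$,
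\[
|w_n-\ell_n|\le4C_4(M+1)K_1^{\kappa-2}+CK_1^2L^{\kappa-2}+C_4(1+K_1)^\kappa\,\cR_{K_1}\one_{E_n} .
\]
Choose $K_1$, and then $L$, so that each of the first two terms is at most $\sigma/3$. Then choose $K$ as required above. The last term tends to $0$ uniformly by Lemma \ref{lem:small}.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
We may assume $N=1$. Take $r_*\ge1+C_0$ so large that \eqref{eq:norm}, and Lemma \ref{lem:flat} for the value of $\sigma$ chosen below, hold for $r\ge r_*$. The bound on $\Phi$ is then part of \eqref{eq:d}.

Let $r_k=2^{-k}R$ for $0\le k\le m$, where $r_m\in[r_*,2r_*)$. Let $\ell_k$ be a best corrected affine approximation of $u$ in $L^\infty(\{\fd\le r_k\})$, and put $\ell_{-1}=0$. Define
\[
D_k=r_k^{-\kappa}\|u-\ell_k\|_{L^\infty(\{\fd\le r_k\})},\qquad\Theta=R^{-\kappa}+\max_{0\le k\le m}D_k .
\]
Since $|u|\le(1+\fd/R)^\kappa$, we have $D_k\le4r_k^{-\kappa}$, and $\Theta$ is finite. By \eqref{eq:norm},
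\begin{equation}\label{eq:tele}
\|\ell_k-\ell_{k-1}\|_{r_k}\le C\Theta r_k^\kappa\qquad(0\le k\le m).
\end{equation}
We claim that
\begin{equation}\label{eq:growth}
|u-\ell_k|\le C_5\Theta\,(r_k+\fd)^\kappa\qquad\text{on }\bP\cap B_R .
\end{equation}
This is clear where $\fd\le r_k$. At any other point choose $i<k$ with $r_{i+1}<\fd\le r_i$, or $i=-1$ if $\fd>R$. Then $|u-\ell_i|\le C\Theta\fd^\kappa$. Since $\kappa>1$, \eqref{eq:tele} gives
\[
|\ell_k-\ell_i|\le C\Theta\sum_{i<n\le k}r_n^\kappa(1+\fd/r_n)\le C\Theta\fd^\kappa ,
\]
which proves \eqref{eq:growth}. The constant $C_5\ge1$ does not depend on $\sigma$.

Take $\sigma=1/(2C_5)$ and let $K$ be given by Lemma \ref{lem:flat}. Suppose $2Kr_k\le R$. Then $w=(u-\ell_k)/(C_5\Theta r_k^\kappa)$ satisfies \eqref{eq:hyp} with $r=r_k$: the first bound is \eqref{eq:growth}, and the right side of its equation is at most $(r_k/R)^{2-\kappa}r_k^{-2}$ in absolute value because $\Theta\ge R^{-\kappa}$. So $D_k\le\Theta/2$. For the remaining $k$ we have $D_k\le4(2K)^\kappa R^{-\kappa}$. Hence $\Theta\le CR^{-\kappa}$.

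Now \eqref{eq:growth} for $k=m$ and \eqref{eq:d} give \eqref{eq:reg} with $c+\xi\cdot\Phi=\ell_m$. Finally, \eqref{eq:tele} gives $\|\ell_m\|_R\le C\sum_k(r_k/R)^{\kappa-1}\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liou}]
Choose a rational $\kappa'\in(\kappa,2)$. On $B_R$, a harmonic function of the stated growth satisfies the hypothesis of Theorem \ref{thm:reg} with exponent $\kappa'$ and with $N$ of order $R^\kappa$. We obtain corrected affine functions $\ell_R$ with $|u-\ell_R|=O(R^{\kappa-\kappa'})(r_*+|x|+\cX)^{\kappa'}$ on $\bP\cap B_R$. By \eqref{eq:norm} their coefficients converge, so $u$ is corrected affine. Conversely, corrected affine functions have the stated growth by \eqref{eq:d}, and $1,\Phi_1,\dots,\Phi_d$ are linearly independent by \eqref{eq:norm}.
\end{proof}

\section{Geometric Rigidity}\label{sec:rig}

On a bounded Lipschitz domain and for $1<s<\infty$,
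\begin{equation}\label{eq:FJM}
\min_{Q\in SO(d)}\|\nabla u-Q\|_{L^s}\le C\|\dist(\nabla u,SO(d))\|_{L^s} ;
\end{equation}
see \cite{FJM} for $s=2$ and \cite{CS} for general $s$.

\begin{proof}[Proof of Theorem \ref{thm:rig}]
\emph{Conductivity implies rigidity.} Fix $L\in\mathbb N$ and let $I_L=\eta_L*\nabla\cU(\mathrm{id})$. By Lemma \ref{lem:mean}, $I_L$ is stationary and $\gamma_L=\|I_L-I\|_{L^p(\Omega)}\to0$ as $L\to\infty$.

As for (L2), \eqref{eq:FJM} shows that almost surely there is $N$ such that, for all $u$,
\[
\min_{Q\in SO(d)}\int_{\bP\cap B_L^*}|\nabla u-Q|^p\le N\int_{\bP\cap B_N}\dist(\nabla u,SO(d))^p .
\]
Let $Y_N$ be the stationary set of centres around which this holds, so that $\P(Y_N)\to1$. For $z\in Y_N$, we apply \eqref{eq:ext} to $u-Qx$ and find a rotation $Q$ with
\begin{equation}\label{eq:locrig}
|\nabla(\eta_L*\cU u)(z)-QI_L(z)|^p+\int_{\bP\cap B_L(z)}|\nabla u-Q|^p\le C_{L,N}\int_{\bP\cap B_N(z)}\dist(\nabla u,SO(d))^p .
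\end{equation}

Let $u_n$ be as in the theorem, $\bP_n=\eps_n\bP$ and $v_n=\eta_{\eps_nL}*\cU_{\eps_n}u_n$. For $x\in B_{3/2}$ put
\[
d_n(x)=\min_{Q\in SO(d)}\Big(|\nabla v_n(x)-Q|+\int_{\bP_n}\eta_{\eps_nL}(x-y)|\nabla u_n(y)-Q|\,dy\Big).
\]
By \eqref{eq:ext}, $d_n$ is bounded in $L^p(B_{3/2})$. As in Step 1 of Lemma \ref{lem:bounded}, \eqref{eq:locrig} shows that $(d_n-|I_L-I|(\cdot/\eps_n))_+\to0$ in measure. So for $1<s<p$ we get $\|d_n\|_{L^s(B_{3/2})}\le C\gamma_L+o(1)$.

Since $\dist(\nabla v_n,SO(d))\le d_n$, \eqref{eq:FJM} gives rotations $Q_n$ with $\|\nabla v_n-Q_n\|_{L^s(B_{3/2})}\le C\gamma_L+o(1)$. Therefore
\[
\int_{\bP_n\cap B_1}|\nabla u_n-Q_n|\le\int_{B_{3/2}}\big(d_n+|\nabla v_n-Q_n|\big)\le C\gamma_L+o(1).
\]
Let $L\to\infty$, and use $|F-Q|^p\le C\dist(F,SO(d))^p+C|F-Q|$ for matrices $F$ and rotations $Q$.

\emph{Rigidity implies conductivity.} Suppose $a_p(\xi)=0$ with $|\xi|=1$. Choose a rotation $Q\ne I$ and bounded $\psi_m\in\cW^p$ with $\av{|\xi+\nabla\psi_m|^p}\le m^{-p-1}$. Set
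\[
u_{m,\eps}(x)=x+\min\big\{1,\ m\big(\xi\cdot x+\eps\psi_m(x/\eps)\big)_+\big\}(Q-I)x .
\]
For small $\eps$, the gradient equals $I$ on one side of the layer $\{|\xi\cdot x|\le2/m\}$ and $Q$ on the other. By the ergodic theorem,
\[
\limsup_{\eps\to0}\int_{\eps\bP\cap B_2}\dist(\nabla u_{m,\eps},SO(d))^p\le C/m .
\]
A diagonal sequence violates the implication in the theorem.
\end{proof}

\section{Sample Geometries}\label{sec:ex}

By Lemma \ref{lem:current}, a domain that satisfies Assumption \ref{ass} and contains a $p$-conducting stationary subdomain is $p$-conducting, however irregular the remaining part is.

\subsection{Rooms and Passages}

\begin{example}\label{ex}
Let $\sigma_z\in(0,1/20)$, $z\in\mathbb Z^d$, be independent and identically distributed, with $\P(\sigma_z\le t)\ge1/|\log t|$ for small $t$. Remove from $\Rd$ each shell $\{1/8\le|x-z|\le1/4\}$, except for one open radial cylindrical passage of radius $\sigma_z$. Shift the result by a uniform vector in $[0,1]^d$. This domain satisfies Assumption \ref{ass}.

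It is $p$-conducting for every $p$. To see this, write $e_i=\diver\Sigma$ with an affine skew matrix field $\Sigma$. Take $\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. Then $j_i=e_i-\sum_z\diver(\zeta\Sigma)(\cdot-z)$, shifted with the domain, is a bounded current as in Lemma \ref{lem:current}.

Now consider the cells well inside $B_R$ with $\sigma_z\le t$. Let $u$ be $1$ in their inner balls, decay radially to $0$ along their passages, and vanish elsewhere. For large $R$,
\[
R^{-d}\int_\bP|\nabla u|^p\le Ct^{d-1},\qquad R^{-d}\int_{B_R}|\nabla v|\ge c/|\log t|
\]
for every $v\in W^{1,1}(B_R)$ with $v=u$ on $\bP\cap B_R$. The second bound is Poincar\'e's inequality in each of these cells. Letting $t\to0$ shows that Theorem \ref{thm:ext}(iii) fails for $\bG=\bP$. So the exceptional set cannot be removed. Theorems \ref{thm:ext}, \ref{thm:reg} and \ref{thm:rig} nevertheless apply to this domain.
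\end{example}

\subsection{The Complement of a Poisson Ball Process}

Lemma \ref{lem:transfer} uses only stationary test functions that are smooth on $\Rd$. So the currents of Lemma \ref{lem:current} exist as soon as the usual effective conductivity, defined with such test functions, is positive definite. Heida, Jahnel and Vu \cite{HJV} prove this positivity for the unbounded part of the complement of a Poisson Boolean model with fixed radius, in the subcritical regime considered there. The spheres are almost surely in general position, so this connected set is locally Lipschitz. All our results with $p=2$ therefore apply to it directly, without thinning or regularization.

\section*{Nomenclature}

\noindent
$\av{\cdot}$, $\cW^p$, $\cV^p$, $a_p$: Section 1.\\
$\cE_B$, regular ball, ``all large balls'': Section \ref{sec:poi}.\\
$\rho$, $\cM$, $\bG$, $\cU$, $\fr$: Section \ref{sec:ext}.\\
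$\Phi$, $A$, $\cX$, $\Psi$, $\fd$, $M$: Section \ref{sec:barrier}.\\
$\|\ell\|_r$, $\cR_K$: Section \ref{sec:reg}.

\end{document}
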